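\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\G}{\mathcal G}
\newcommand{\Ex}{\mathbf E}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The optimal Hausdorff gauge]{The optimal Hausdorff gauge for geometrically infinite Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let
$\varphi(r)=r^2\big(\log\frac1r\,\log\log\frac1r\,\log\log\log\frac1r\big)^{1/2}$.
We show the following.
\begin{enumerate}
\item The limit set of every finitely generated, geometrically infinite Kleinian group has positive $\varphi$-Hausdorff measure.
\item For each gauge $\varphi_1=o(\varphi)$ there is such a group whose limit set has zero $\varphi_1$-measure.
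\end{enumerate}
In particular the Bishop--Jones law of the iterated logarithm fails without a lower bound on the injectivity radius, and the exact loss is a factor $(\log\log\frac1r)^{1/2}$.
\end{abstract}
\maketitle

\section{Statement of results}

Let $G$ be a discrete group of orientation preserving isometries of the hyperbolic $3$-ball $\B$, with limit set $\Lambda(G)\subset S^2$ and ordinary set $\Omega(G)=S^2\setminus\Lambda(G)$. We call $G$ \emph{Kleinian} if $\Omega(G)\neq\emptyset$, and \emph{geometrically infinite} if it has no finite sided fundamental polyhedron. We write $\delta(G)$ for its critical exponent, $\rho$ for hyperbolic distance, and $C(M)$ for the convex core of $M=\B/G$.

A \emph{gauge} is a continuous increasing function vanishing at $0$. The Hausdorff measure and content of a gauge $\varphi$ are denoted $H_\varphi$ and $H^\infty_\varphi$. From now on $\psi$ and $\varphi$ are the functions
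$$\psi(t)=\sqrt{t\,\log t\,\log\log t},\qquad \varphi(r)=r^2\,\psi(\log\tfrac1r),$$
with $\psi(t)=\psi(100)$ for $t\le100$.

Bishop and Jones \cite{BJ1} proved that the limit set of a finitely generated, geometrically infinite group has Hausdorff dimension $2$. We replace this by the best possible statement about Hausdorff measures.

\begin{thm}\label{A}
If $G$ is a finitely generated, geometrically infinite Kleinian group, then $H_\varphi(\Lambda(G))>0$.
\end{thm}

\begin{thm}\label{B}
Let $\varphi_1$ be a gauge with $\varphi_1(r)/\varphi(r)\to0$ as $r\to0$. There is a geometrically infinite Kleinian group $G$, isomorphic to the fundamental group of a closed surface of genus $3$, with $H_{\varphi_1}(\Lambda(G))=0$.
\end{thm}

\begin{cor}\label{C}
A finitely generated Kleinian group is geometrically infinite iff its limit set has positive $H_\varphi$ measure. This is false for every gauge which is $o(\varphi)$.
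\end{cor}

The corollary follows because geometrically finite Kleinian groups have $\delta(G)=\dim\Lambda(G)<2$, by Sullivan \cite{Su2} and Tukia \cite{Tu}.

The closest earlier result to Theorem~\ref{A} is in a second paper of Bishop and Jones \cite{BJ2}. Confirming a conjecture of Sullivan \cite{Su1}, they obtained positive measure for the gauge
$$\varphi_0(r)=r^2\sqrt{\log\tfrac1r\,\log\log\log\tfrac1r},$$
assuming that the injectivity radius of $M$ is bounded below. Boulanger's heat kernel estimates \cite{Bou} make the same assumption. Without it, the results known to us concern dimension only. The strongest is the theorem of Mj and Yang \cite{MY} that the non-conical limit set has dimension $2$, which answered a question of Kapovich and Liu \cite{KL}. Theorem~\ref{A} allows arbitrary cusps and short geodesics. Theorem~\ref{B} with $\varphi_1=\varphi_0$ shows that the hypothesis in \cite{BJ2} cannot be dropped.

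Our theorems identify the optimal gauge for the class of all these groups. They do not give the exact gauge of an individual group, and the example in Theorem~\ref{B} depends on $\varphi_1$.

The idea of relating the size of $\Lambda(G)$ to the growth of a positive harmonic function on $M$ is Sullivan's, and is the basis of \cite{BJ2}. The new difficulty is that Brownian motion can cross a thin part in one jump, and arrive much too early at a place where the function is large. We therefore discard jumps which multiply the value of the function by a large factor. To make up for them, the flux through the level $e^k$ has to grow by about $1+\frac1{2k}$ when $k$ increases by $1$. The product of these factors is $\sqrt k$, and this is the ratio $\varphi/\varphi_0$. The constant $\frac12$ comes from the norm of the one-sided Hardy--Littlewood maximal operator.

The examples for Theorem~\ref{B} are made from Agol's octahedral blocks \cite{Ag}. They are obtained by repeated Dehn filling, a method going back to Thurston and to Bonahon and Otal \cite{BO}. Neither proof uses tameness or the classification of ends.

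Here is the plan.
\begin{description}
\item[Section \ref{thin}] Estimates for harmonic functions in tubes and cusps.
\item[Section \ref{long}] A sharp inequality for long jumps.
\item[Section \ref{flux}] Construction of a function whose flux grows like $\sqrt k$.
\item[Section \ref{pfA}] Proof of Theorem~\ref{A}.
\item[Section \ref{stacks}] Explicit manifolds on which the loss $\sqrt k$ occurs.
\item[Section \ref{content}] A Hausdorff content estimate for these manifolds.
\item[Section \ref{pfB}] Proof of Theorem~\ref{B}.
\end{description}
We write $x\lesssim y$ for $x\le Cy$. Brownian motion has generator $\Delta$.

\section{Harmonic functions in the thin parts}\label{thin}

Let $G$ be torsion free and non-elementary. Remove a collar of width $2$ from each component of the Margulis thin part of $M$, and discard the tubes whose remaining radius is less than $3$. We call what is left the \emph{thin parts}. A thin part $T$ is a cusp, or the $R$-neighborhood of a closed geodesic of length at most $1$. For cusps we put $R=\infty$. The closure $M_0$ of the complement of the thin parts is connected and has injectivity radius bounded below. Let $\sigma$ be area on $\partial M_0$.

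Let $\tilde T$ be a lift of $T$. For a cusp we take $\tilde T$ to be the set of points of height at least $1$ in the upper half-space. For a tube we use coordinates in which the metric is $dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,d\zeta^2$. The surfaces $\partial\tilde T$ and $\partial T$ are flat abelian groups, acting isometrically on $\tilde T$ and $T$. We write them additively, and $|z|$ is the flat distance to $0$. Note that $\operatorname{diam}\partial T\lesssim e^R$. The outward normal geodesics identify $\partial\tilde T$ with $\Sigma=\C$ for a cusp, and with $\Sigma=\C\setminus\{0\}$, by $(\theta,\zeta)\mapsto e^{\zeta+i\theta}$, for a tube.

Let $Pv$ be the bounded harmonic extension to $T$ of a function $v$ on $\partial T$. At depth $d$ it is the convolution of $v$ with a symmetric probability measure $\omega_d$. Away from $0$ put $J=\lim_{d\to0}\omega_d/d$. We also write $J(x,\cdot)$ for the translate of $J$ by $x$, and $dJ=\sigma(dx)J(x,dy)$. If $\partial_n$ is the derivative into $T$, then
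\begin{gather}
\partial_nPv(x)=\mathrm{p.v.}\!\int(v(y)-v(x))\,J(x,dy),\label{DN}\\
E_T(v):=\int_T|\nabla Pv|^2=\frac12\iint(v(y)-v(x))^2\,dJ.\label{Douglas}
\end{gather}
The first formula holds for bounded $v$ of class $C^{1,\alpha}$ near $x$. The second is the Douglas formula (see \cite{CFY}). The same notation is used on $\partial\tilde T$.

For a function $f$ on $M_0$, extended by $P$, let $\N f(x)$ be the sum of its derivatives in the two normal directions pointing away from $\partial M_0$ at $x$. Thus the singular part of $\Delta f$ is $(\N f)\sigma$.

\begin{lemma}\label{tails}
We have $\int_{|z|\le1}|z|^2J(dz)\lesssim1$. For $1\le s\le e^R$ and $d\le R-1$,
$$J(|z|>s)\lesssim s^{-2},\qquad \omega_d(|z|>s)\lesssim e^{2d}s^{-2}.$$
On $\partial T$ these bounds hold for all $s\ge1$. If $v$ is $\lambda$-Lipschitz on $\partial T$, then at depth $d$ we have $|Pv-v|\lesssim\lambda e^d$.
\end{lemma}

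\begin{proof}
For $1\le t\le R-1$ take the plane orthogonal, at depth $t$, to the normal geodesic through $0$. Let $\varrho$ be the signed distance to it, positive on the deep side. The function $H=\frac12(1+\tanh\varrho)$ is harmonic. On $\partial\tilde T$ the quantity $\sinh\varrho+\sinh t$ equals $\frac12e^{-t}|z|^2$ for a cusp, and
$$\sinh(R-t)\cosh R\,(\cosh\zeta-1)+\cosh(R-t)\sinh R\,(1-\cos\theta)$$
for a tube. In both cases it is $\gtrsim e^{-t}|z|^2$.

So $H-H(0)$ is nonnegative on $\partial\tilde T$ and at least $\frac14$ for $|z|\ge Ce^t$. When $t=1$ it is $\gtrsim\min(|z|^2,1)$. At depth $d\le t$ over $0$ it is $\lesssim\min(d,1)e^{2(d-t)}$. Since $H=PH$, the bounds on $\omega_d$ and $J$ follow. The rest follows from $\operatorname{diam}\partial T\lesssim e^R$ and integration.
\end{proof}

We also need the correct constant in $J$. Let $\omega(y,\cdot)$ be harmonic measure in $\B$, seen from $y\in\partial\tilde T$. Its density at $y+z\in\Sigma$ is a multiple of $N(z)^{-2}$. For a cusp it is $\pi^{-1}N^{-2}dA$ with $N=1+|z|^2$. For a tube it is $(4\pi)^{-1}N^{-2}d\theta\,d\zeta$ with $N=\cosh R\cosh\zeta-\sinh R\cos\theta$. Since this is at least $\sinh R(\cosh\zeta-\cos\theta)$, in both cases
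\begin{equation}\label{conf}
\sigma(dy)\,\omega(y,dx)\le\frac{\coth R}{\pi}\,\frac{dA(x)\,dA(y)}{|x-y|_\C^4},
\end{equation}
where $A$ and $|\cdot|_\C$ are Euclidean area and distance in $\Sigma$.

\begin{lemma}\label{sharpJ}
Let $s\le e^R$ be large. Suppose $Z^*\subset\partial\tilde T$ contains the $s$-neighborhood of $Z$ and is at distance at least $s$ from $y$. Then
$$J(y,Z)\le(2+C/s)\,\omega(y,Z^*).$$
For a cusp, with $z=(z_1,z_2)$, we have $J(z_1>s)=\frac12s^{-2}(1+O(s^{-1/2}))$.
\end{lemma}

\begin{proof}
Let $H=\omega(\cdot,Z^*)$. The formulas for $N$ give $H\ge1-Cs^{-2}$ on $Z$. For $|z|\le s\le|z_0|$ they give
$$\tfrac12\big(N(z_0+z)+N(z_0-z)\big)\le N(z_0)(1+C|z|^2/s^2).$$
(For a tube use the addition formulas and $N(z_0)\gtrsim\cosh R\cosh\zeta_0\min(1,\zeta_0^2+\theta_0^2)$.) Since $N^{-2}$ is a convex function of $N$,
$$H(y+z)+H(y-z)-2H(y)\ge-CH(y)|z|^2/s^2\qquad(|z|\le s).$$
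Split (\ref{DN}) at $|z|=s$ and use Lemma~\ref{tails}. This gives
$$\partial_nH(y)\ge(1-Cs^{-2})J(y,Z)-CH(y)s^{-2}\log s.$$
Every positive harmonic function on $\B$ satisfies $|\nabla H|\le2H$, so the first claim follows.

For the second claim, the upper bound is the first claim with $Z^*=\{z_1>s-\sqrt s\}$. For the lower bound let $H=\omega(\cdot,\{z_1>s+\sqrt s\})$. Then $\partial_nH(0)=\frac12s^{-2}(1+O(s^{-1/2}))$. In (\ref{DN}) the set $|z|\le s/2$ contributes $O(s^{-4}\log s)$. The rest of $\{z_1\le s\}$ contributes $O(s^{-3})$, because $H\lesssim1/s$ there. The remainder is at most $J(z_1>s)$.
\end{proof}

\begin{lemma}\label{smooth}
Let $v$ be bounded and $\lambda$-Lipschitz on $\partial T$, and let $1\le D\le R-1$. There is a smooth bounded $w$ on $\partial T$ with
$$|w-v|\lesssim\lambda e^D,\qquad\int_{\partial T}|\nabla w|^2\le\frac{\coth(R-D)}{D}\,E_T(v).$$
The Dirichlet integral is taken in the conformal structure of $\Sigma$.
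\end{lemma}

\begin{proof}
The tangential energy of $Pv$ on the surface at depth $d$ is at least $\tanh(R-d)$ times this Dirichlet integral. Take for $w$ the restriction of $Pv$ to a suitable depth $d\in(0,D]$, and use Lemma~\ref{tails}.
\end{proof}

\section{Long jumps carry little energy}\label{long}

The next inequality determines the power of $\log\log\frac1r$ in Theorem~\ref{A}. The averaging over directions in its proof is borrowed from Davies' proof of Hardy's inequality \cite{Da}.

\begin{prop}\label{hardy}
Let $k$ be large and $\eta=2k^{-1/4}$. Let $v>0$ be bounded on $\partial T$, with Lipschitz constant at most $k^2e^{-k}\inf v$. Then
$$\iint_{v(x)\le\eta v(y)}v(y)^2\,dJ\le\frac{2+Ck^{-1/4}}{k}\,E_T(v).$$
\end{prop}

\begin{proof}
We may assume some pair satisfies $v(x)\le\eta v(y)$. Then $e^R\gtrsim e^k/k^2$. Lemma~\ref{smooth} with $D=k-4\log k$ gives $w$ with
$$|w-v|\lesssim k^{-2}\inf v,\qquad\int|\nabla w|^2\le\Big(1+C\frac{\log k}{k}\Big)\frac{E_T(v)}k.$$
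Apply Lemma~\ref{sharpJ} with $s=k$ to the lifts of $Z=\{v\le\eta v(y)\}$ and $Z^*=\{w\le2\eta w(y)\}$. By (\ref{conf}), the left side of the proposition is at most $(2+C/k)I/\pi$, where
$$I=\int w(y)^2\int_{w(x)\le2\eta w(y)}\frac{dA(x)}{|x-y|_\C^4}\,dA(y).$$
Here $x$ ranges over $\Sigma$, and $y$ over a fundamental domain for $\pi_1(T)$.

Let $d(y,\alpha)$ be the Euclidean distance from $y$, in direction $\alpha$, to the first point where $w\le2\eta w(y)$. The inner integral is at most $\frac12\int_0^{2\pi}d(y,\alpha)^{-2}d\alpha$. Let $g_\alpha$ be the negative part of the derivative of $w$ in direction $\alpha$, and let $g_\alpha^*$ be its one-sided maximal function in that direction. Then
$$(1-2\eta)\,w(y)\le d(y,\alpha)\,g_\alpha^*(y).$$

The one-sided maximal operator has norm at most $2$ on $L^2(\mathbb R)$ \cite{HL}. The same bound holds for any measure preserving flow. Hence
$$\iint(g^*_\alpha)^2dA\,d\alpha\le4\iint g_\alpha^2\,dA\,d\alpha.$$
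For a cusp we apply the bound to the linear flows on $\partial T$. For a tube, $\pi_1(T)$ is generated by a map $z\mapsto\lambda z$ with $|\lambda|>1$, and both integrands are invariant measures on pairs $(y,\alpha)$. We may therefore integrate over the pairs whose line is at a distance in $[1,|\lambda|)$ from $0$, and apply the bound on each line.

Since $\int_0^{2\pi}g_\alpha^2\,d\alpha=\frac\pi2|\nabla w|^2$, we obtain $I\le\pi(1-2\eta)^{-2}\int|\nabla w|^2$.
\end{proof}

\section{A function with slowly growing flux}\label{flux}

Now let $G$ be as in Theorem~\ref{A}. By Selberg's lemma we may assume it is torsion free. We use two standard facts.

First, $C(M)\cap M_0$ is not compact, since $G$ is geometrically infinite \cite{Bow}. Second, $\partial C(M)$ meets every bounded neighborhood of $M_0$ in a compact set. This holds because, by the Ahlfors finiteness theorem, $\partial C(M)$ is a surface of finite area whose ends run out cusps of $M$ \cite{EM}.

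Let $V(x)$ be the minimum of $1$ and the distance from $x$ to the union of $C(M)$ and the thin parts. By the second fact, each point of $M_0\setminus C(M)$ is joined, by a path of bounded length in $M_0$, to a ball of fixed radius on which $V\ge\frac12$.

For a large constant $a$, and $s\ge0$, put
$$W(s)=\sqrt{\log(a+s)},\qquad\Phi(s)=(a+s)W(s).$$
Given a function $u$, the \emph{excess} of a jump from $x$ to $y$ is
$$\Xi(x,y)=\big(u^+(y)-\Phi(u^+(x))\big)^+.$$

\begin{prop}\label{main}
There are $a$, $c>0$ and $x_0\in M_0$ with the following property. For each compact $K\subset M$ there is a bounded $u\ge0$, of class $C^{1,1/2}$ on $M_0$ and extended by $P$, such that $u(x_0)\ge c$ and:
\begin{enumerate}
\item $|\nabla u|\le W(u)$ on $M_0$, $\int Vu\le1$, and $u\lesssim1$ on $M_0\setminus C(M)$.
\item If $x,y\in\partial T$ and $u(x)\le u(y)$, then
$$u(y)-u(x)\lesssim W(u(y))\,\frac{|x-y|}{\log(2+|x-y|)}.$$
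\item $\Delta u=Vu$ at the interior points of $M_0$ lying in $K$ or outside $C(M)$.
\item $\N u(x)=\int\Xi(x,y)J(x,dy)$ for $x\in K\cap\partial M_0$.
\end{enumerate}
The constants do not depend on $K$.
\end{prop}

\begin{proof}
Until $a$ is fixed in Step 3, implied constants depend only on $G$.

\smallskip\noindent\emph{Step 1: a fixed point.}
Let $\beta\ge0$ be a smooth bump of integral $1$ and fixed size, supported in the interior of $C(M)\cap M_0$. The two facts above allow us to place it arbitrarily far away. Let $\chi:M\to[0,1]$ be $1$-Lipschitz with compact support. Given $A\in\mathbb R$, and $q\in C^{1/2}(\partial M_0)$ vanishing off the support of $\chi$, solve
$$\Delta u=Vu+q\sigma-A\beta$$
weakly in the Hilbert space with norm $(\int|\nabla u|^2+Vu^2)^{1/2}$.

The solution is bounded, by local regularity and truncation. So it equals $Pu$ in the thin parts. By the Schauder estimates for single layer potentials it is $C^{1,1/2}$ on $M_0$, and it depends continuously on $(A,q)$ in the Lipschitz norm on $M_0$. Write
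$$\E(f,g)=\int_{M_0}\nabla f\cdot\nabla g+\frac12\iint(f(y)-f(x))(g(y)-g(x))\,dJ,$$
where all thin parts are included in the second term. For bounded $f$ of finite norm, (\ref{Douglas}) gives
\begin{equation}\label{weak}
\E(u,f)+\int Vuf+\int qf\,d\sigma=A\int\beta f.
\end{equation}

Let $m=\sup_{M_0}|\nabla u|/W(u^+)$ and $\tau=\min(1,(2-2m)^+)$. Define
$$q'(x)=\tau\chi(x)\int\Xi(x,x+z)J(dz),\qquad A'=\tau+\int q'd\sigma.$$
Suppose $m\le1$, and put $s=u^+(x)$. For $|z|\ge1$ we have $u^+(x+z)-s\lesssim W(s)|z|^{5/4}$. So $\Xi(x,x+z)=0$ unless $|z|\gtrsim(a+s)^{4/5}$. The gradient of $\Xi(x,x+z)$ in $x$ is $\lesssim W(s)^2|z|^{1/4}$. Lemma~\ref{tails} now gives
\begin{equation}\label{qlip}
|q'|+|\nabla q'|\lesssim1 .
\end{equation}
Thus $(A,q)\mapsto(A',q')$ is continuous with relatively compact range. By Schauder's theorem it has a fixed point. There $\tau>0$, since otherwise $u=0$ and $\tau=1$. Hence $m<1$.

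Take $f=-u^-$ in (\ref{weak}). We have
$$\E(u,-u^-)=\E(u^-,u^-)+\iint u^-(x)u^+(y)\,dJ,$$
and the last term is at least $\int qu^-d\sigma$. It follows that $u\ge0$. Testing with $(u-\max_{\operatorname{supp}\beta}u)^+$ shows that $u$ takes its maximum on the support of $\beta$.

\smallskip\noindent\emph{Step 2: the flux.}
Put
$$F(b)=1+\iint\big(\min(u(y),b)-\Phi(u(x))\big)^+dJ.$$
This is finite and increasing, $F(a)=1$, and $A\le F(\max u)$.

Let $g$ be increasing and Lipschitz, with $g(0)=0$, and constant on $[b,\infty)$. Use $f=g(u)$ in (\ref{weak}). Then
$$\E(u,g(u))+\int Vu\,g(u)\le g(b)+\iint\Xi(x,y)\big(g(b)-g(u(x))\big)dJ.$$
Subtracting $\iint\Xi\,(g(u(y))-g(u(x)))\,dJ$ from both sides gives
\begin{multline}\label{star}
\int Vu\,g(u)+\int_{M_0}g'(u)|\nabla u|^2\\
+\iint_{u(x)<u(y)}\big(g(u(y))-g(u(x))\big)\big(u(y)-u(x)-\Xi\big)dJ\le g(b)F(b).
\end{multline}
All three terms on the left are nonnegative. Taking $g(s)=\min(s,\eps)$ and letting $\eps\to0$ gives $\int Vu\le1$. Since $m<1$, it follows that $u\lesssim W(0)$ on $M_0\setminus C(M)$.

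Let $[s]_{b'}^b=\min(\max(s,b'),b)$, and take $g(s)=[s]_{b'}^b-b'$. If $s<s'$, then $g(s')-g(s)$ is at most $b-b'$. It is also at most
$$\big(\min(s',\Phi(s))-s\big)+\big(\min(s',b)-\Phi(s)\big)^+.$$
So (\ref{star}) yields
\begin{equation}\label{clamp}
\E\big([u]_{b'}^b,[u]_{b'}^b\big)\le2(b-b')F(b).
\end{equation}

We claim that
\begin{equation}\label{growth}
F(b)\lesssim W(b)/W(0).
\end{equation}
Let $k\ge\log a$, $b_0=e^k$ and $b=e^{k+\sqrt k}$. Put $\gamma(s)=([s]_{b_0/k}^b)^{1/2}$ and $v=\gamma(u)$. Define $g$ by $g(0)=0$ and $g'=(\gamma')^2$, so that $g(b)=\frac14(\sqrt k+\log k)$. For $s<s'$ and $s''=\min(s',\Phi(s))$,
\begin{align*}
(\gamma(s')-\gamma(s))^2&\le(\gamma(s'')-\gamma(s))^2+\gamma(s')^2-\gamma(s'')^2\\
&\le(s''-s)(g(s')-g(s))+(\min(s',b)-\Phi(s))^+.
\end{align*}
By (\ref{star}), therefore, $\E(v,v)\le(g(b)+1)F(b)$.

A pair $(x,y)$ contributes to $F(b)-F(b_0)$ only if $u(y)>b_0$ and $\Phi(u(x))<\min(u(y),b)$. Such a pair satisfies $v(x)\le2k^{-1/4}v(y)$, and it contributes at most $v(y)^2$. Since $m<1$, Proposition~\ref{hardy} applies to $v$ on every $\partial T$. Summing over $T$,
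$$F(b)-F(b_0)\le\Big(\frac1{2\sqrt k}+Ck^{-3/4}\Big)F(b).$$
Apply this with $k_0=\log a$ and $k_{i+1}=k_i+\sqrt{k_i}$. We get
$$\log F(e^{k_{i+1}})-\log F(e^{k_i})\le\tfrac12\log(k_{i+1}/k_i)+Ck_i^{-3/4}.$$
Since $\sum k_i^{-3/4}\lesssim1$, this proves (\ref{growth}).

\smallskip\noindent\emph{Step 3: the gradient.}
Fix $x\in M_0$ and write $W=W(u(x))$. On a ball in $M$ of fixed radius about $x$, the oscillation of $u$ is $\lesssim W$, by Lemma~\ref{tails}. On this ball $Vu\lesssim W$. Also $A\beta\lesssim W$, by (\ref{growth}) and the location of the maximum of $u$. With (\ref{qlip}), the Schauder estimates show that $\nabla u$ has $C^{1/2}$ norm $\lesssim W$ on the part of a smaller ball lying in $M_0$.

If $|\nabla u(x)|>W/2$, the energy of $u$ on that set is therefore $\gtrsim W^2$. By (\ref{clamp}) and (\ref{growth}) it is $\lesssim W^2/W(0)$. Fix $a$ so large that this is impossible. Then $m\le\frac12$ and $\tau=1$. This proves (1). It also proves (3) and (4), provided $\chi=1$ on $K$ and $\beta$ is far from $K$.

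\smallskip\noindent\emph{Step 4: proof of (2).}
Let $r=|x-y|$, $\delta=u(y)-u(x)$ and $W=W(u(y))$. We may assume that $r$ is large and $\delta\ge W\sqrt r$. Apply Lemma~\ref{smooth} to $v=[u]_{u(x)}^{u(y)}$, with $D=\frac14\log r$. The resulting $w$ changes by at least $\delta/2$ along each segment parallel and close to a shortest segment from $x$ to $y$. These segments fill a strip of fixed width, with bounded multiplicity. Hence $\int|\nabla w|^2\gtrsim\delta^2/r$, and
$$\delta^2r^{-1}\log r\lesssim E_T(v)\lesssim\delta W$$
by (\ref{clamp}) and (\ref{growth}). This is (2).

\smallskip\noindent\emph{Step 5: the lower bound.}
Let $f(x)=(1-\rho(x,C(M)))^+$ on $M_0$. Its gradient has compact support. By Lemma~\ref{tails} the measure
$$d\nu=(f(y)-f(x))^+\min(1,|x-y|)\,dJ$$
is finite. Use $f$ in (\ref{weak}), with $A=1+\int q\,d\sigma$ and $(f(y)-f(x))^+\le1-f(x)$. We obtain
\begin{multline*}
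1\le\int_{M_0}\nabla u\cdot\nabla f+\int Vuf\\
+\iint(f(y)-f(x))^+\big(u(y)-u(x)-\chi(x)\Xi\big)\,dJ .
\end{multline*}
In the last integral $x\notin C(M)$, so $u(x)\lesssim1$. Where $\chi(x)=1$, the integrand is thus bounded above by a fixed multiple of $d\nu$. Elsewhere it is bounded by $C_\beta\,d\nu$, since (1) bounds $\max u$ in terms of the position of $\beta$.

Take $\beta_n$ tending to infinity. Then take $\chi_n$ equal to $1$ on a ball of radius at least $n$, so large that the set $\{\chi_n(x)<1\}$ contributes at most $\frac12$. The solutions $u_n$ are locally bounded and equi-Lipschitz on $M_0$. If they tended to $0$, Fatou's lemma would give $1\le\frac12$. So a subsequence is bounded below at some point $x_0$, and we take $u=u_n$ with $n$ large.
\end{proof}

\section{Proof of Theorem~\ref{A}}\label{pfA}

We first make from $u$ a time dependent subsolution of size $O(\psi(t))$. The construction is an analytic form of the Fuk--Nagaev truncation \cite{FN}.

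Fix a smooth increasing function $e$ with $e(s)=1$ for $s\le0$ and $e(s)=e^s$ for $s\ge1$. For a large constant $A_1$, and integers $j\ge j_0$, put
$$b_j=e^j,\qquad\alpha_j=\frac{8\log j}{b_j},\qquad\lambda_j=A_1\,j\,\alpha_j^2,\qquad t_j=\frac{\log j}{\lambda_j}.$$
For $0\le t<t_j$ let
\begin{align*}
f_j(s,t)&=j^{-4}\exp(\lambda_j(t_j-t))\;s\;e\big(\alpha_j(s-b_j/2)\big),\\
g_j(s,t)&=j^{-5/4}(1-t/t_j)(s+a).
\end{align*}
Both functions are $0$ for $t\ge t_j$. On $M_0$ define
$$U(x,t)=\Big(u(x)-\sum_{j\ge j_0}(f_j+g_j)(u(x),t)\Big)^+,$$
and extend $U(\cdot,t)$ by $P$. Then $U$ is bounded, and it is increasing and right continuous in $t$.

If $t<t_j$ and $s\ge b_j$, then $f_j\ge s$. So $U\le b_j$ for $t<t_j$. Since $t_j$ is comparable to $b_j^2/(j\log j)$, this gives
\begin{equation}\label{Ubound}
U(x,t)\lesssim\psi(t).
\end{equation}
For $s\le b_j/2$ we have $f_j(s,0)=j^{-3}s$. Hence $U(x_0,0)\ge c/2$ if $j_0$ is large.

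\begin{lemma}\label{sub}
One can choose $A_1$ and $j_0$, independently of $K$, so that wherever $U>0$,
$$\partial_t^+U+\Delta U\ge0,\qquad\text{respectively}\qquad\partial_t^+U+\N U\ge0,$$
at the points described in parts (3), respectively (4), of Proposition~\ref{main}.
\end{lemma}

\begin{proof}
Let $s=u(x)$, and consider only the $j$ with $t<t_j$. Since $U>0$, we have $s<b_j$ and $f_j(s)\le s$. Note that $|f_j''|\lesssim\alpha_j^2f_j$, and that $f_j$ is linear on $[0,b_j/2]$.

At an interior point, $|\nabla u|^2\lesssim j$. Where $V>0$ we have $u<b_{j_0}/2$. So $(\Delta-V)f_j(u)\lesssim j\alpha_j^2f_j$, and this is at most $\lambda_jf_j=-\partial_tf_j$ if $A_1$ is large. Also $(\partial_t+\Delta-V)g_j(u)\le0$. The first inequality follows.

Now let $x\in\partial T$. Put $\kappa(y)=\min(1,\Phi(s)/u(y))$. Let $\N^\circ f(x)$ be defined like $\N f(x)$, but with $\kappa(y)f(y)$ in place of $f(y)$ in (\ref{DN}). Then
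$$\N^\circ u(x)=0,\qquad\N^\circ1(x)\le0,\qquad\N U(x)\ge\N^\circ U(x).$$
In particular $\N^\circ g_j(u)\le0$ at $x$.

Call $y$ \emph{near} (for $j$) if $|u(y)-s|\le1/\alpha_j$. Let $\hat f_j(y)=f_j(u(y))$ for near $y$, and $\hat f_j(y)=u(y)$ otherwise. Then $U\ge u-\sum(\hat f_j+g_j(u))$, with equality in a neighborhood of $x$. Subtracting $f_j'(s)\N^\circ u(x)=0$, we get
$$\N^\circ\hat f_j(x)=\int\big[\kappa\hat f_j-f_j(s)-f_j'(s)(\kappa u-s)\big]J(x,dy).$$

For near $y$ the integrand vanishes if $s+1/\alpha_j\le b_j/2$. Otherwise $\kappa(y)=1$, and the integrand is $\lesssim\alpha_j^2f_j(s)(u(y)-s)^2$. By Proposition~\ref{main}(2) and Lemma~\ref{tails}, the near points contribute at most
$$C\alpha_j^2f_j(s)\,j\int\frac{|z|^2}{\log^2(2+|z|)}J(dz)\le\lambda_jf_j(s),$$
if $A_1$ is large.

For the other $y$ the integrand is at most $\Phi(s)+sf_j'(s)\lesssim\sqrt j\,(s+a)$. A shortest segment from $x$ to such a $y$ contains a point where $|u-s|=1/\alpha_j$. So Proposition~\ref{main}(2) gives $|x-y|\gtrsim\sqrt j/\alpha_j$, and these $y$ have $J$-measure $\lesssim\alpha_j^2/j$. Their contribution is $\lesssim j^{-1/2}\alpha_j^2(s+a)$. For large $j$ this is less than
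$$-\partial_tg_j=A_1j^{-1/4}(\log j)^{-1}\alpha_j^2(s+a).$$
Summing over $j$ proves the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Cover $\Lambda(G)$ by finitely many small open disks of radii $r_i=e^{-L_i}$. It suffices to show $\sum\varphi(r_i)\gtrsim1$.

Let $\mathcal D$ be $\B$ minus the open half-spaces over these disks. It contains a fixed lift of $x_0$, and it accumulates on $S^2$ only in $\Omega(G)$. The convex hull of $\Lambda(G)$ and the lifted thin parts accumulate only on $\Lambda(G)$. So the part of $\mathcal D$ within distance $1$ of them is compact. Let $K$ be its projection, take $u$ from Proposition~\ref{main}, and lift $U$ to $\B$. By part (1) of that proposition, $U\le u\to0$ at the ideal boundary of $\mathcal D$.

Let $\varrho_i$ be the distance to the $i$th half-space, and put
$$F_i=\exp\big(-(1-1/L_i)\varrho_i\big)/\cosh\varrho_i .$$
A direct computation gives $\Delta F_i\le-F_i/L_i$ and $|\nabla F_i|\le2F_i$. Let $p$ be a smooth function of the distance to $\partial M_0$, with value $0$ and derivative $1$ at distance $0$, and constant beyond distance $1$. Put
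$$Z_i=\exp(\theta_i(t-p))F_i,\qquad\theta_i=1/(A_2L_i).$$
If $A_2$ is large, then $(\partial_t+\Delta)Z_i<0$ off $\partial M_0$. On $\partial M_0$, the sum of $\partial_tZ_i$ and the two normal derivatives of $Z_i$ is $-\theta_iZ_i<0$.

We have $\psi(t)\lesssim\psi(L_i)e^{\theta_it}$. So by (\ref{Ubound}) there is a constant $A_3$ such that
$$Z=A_3\sum_i\psi(L_i)Z_i$$
dominates $U$ on the planes bounding $\mathcal D$.

Suppose $U-Z$ is positive somewhere on $\mathcal D\times[0,\infty)$. It is upper semicontinuous, $U$ is bounded and vanishes at the ideal boundary, and $Z\to\infty$ locally uniformly as $t\to\infty$. So it attains a positive maximum, at a point off the bounding planes. In $M_0$ this contradicts Lemma~\ref{sub} and the strict inequalities for $Z_i$. Inside a thin part it is also impossible, because there $U$ is harmonic in $x$ and increasing in $t$.

Hence $U\le Z$. At the lift of $x_0$ we have $\varrho_i=L_i+O(1)$, and so
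$$c/2\le U(x_0,0)\lesssim\sum_i\psi(L_i)e^{-2L_i}=\sum_i\varphi(r_i).\qedhere$$
\end{proof}

\section{Stacks of octahedra}\label{stacks}

Let $S$ be a closed surface of genus $3$. Cut it into pairs of pants $Q_1,\dots,Q_4$ so that $Q_i$ and $Q_j$ share exactly one curve $c_{ij}$. A \emph{slab} is a hyperbolic manifold of finite volume with geodesic boundary, homeomorphic to $S\times[0,1]$ with a pants decomposition of this type removed from each boundary component.

Replacing $c_{ij}$ by a curve which crosses it twice is an elementary move on pants decompositions. Agol \cite[proof of Lemma 2.3]{Ag} realizes such a move by a block made of two regular ideal octahedra. The block is bounded by two lower and two upper totally geodesic thrice punctured spheres. Let $[c_{ij}]$ be the double of the block along its upper boundary. We call it a \emph{piece}; it changes $c_{ij}$ and then changes it back.

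A piece $[c_{ij}]$ can be glued isometrically on top of a slab, along the pants playing the roles of $Q_i$ and $Q_j$, and this can be repeated. A finite stack obtained in this way is $S\times[0,1]$ with some level curves removed. The interior curves are rank two cusps.

Filling each interior cusp along the slope $1/n$ gives $S\times[0,1]$ again. Apply Thurston's Dehn filling theorem \cite{Th} symmetrically to the double of the stack. It shows that for large $n$ the filled manifold is a slab, and that as $n\to\infty$ its volume and holonomy converge to those of the stack. Slabs exist, since we can fill a stack made of the six pieces $[c_{ij}]$ alone.

Fix a slab $Y$. In this section and the next, constants may depend on $Y$ but not on the large integer $L$. Let $X_L$ be the complete hyperbolic manifold obtained by attaching four Fuchsian ends (\emph{funnels}) below $Y$, and stacking the following on top.
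\begin{enumerate}
\item The \emph{plateau}: for $i=1,2,\dots,L,L,\dots,2,1$ in turn, a run of $i$ copies of $[c_{12}]$, followed by one copy of $[c_{23}]$.
\item The \emph{slope}: $L$ identical periods, each consisting of the five pieces $[c]$ with $c\ne c_{14}$.
\item The \emph{chain}: infinitely many identical periods, each consisting of all six pieces.
\end{enumerate}
Here $M_0$ denotes the complement of the cusp neighborhoods in which the pants curves have a fixed small horocyclic length. Fix $o\in Y\cap M_0$.

The curve $c_{14}$ survives from the top of $Y$ to the first period of the chain. It gives a rank two cusp $T$, and $\partial T$ is a long torus of bounded width. In its long direction $\partial T$ consists of four parts. There is a \emph{low arc}, of length comparable to $L^2$, in $Y$ and the plateau. There are two arcs, of length comparable to $L$, running up the slope from the two ends of the low arc. A bounded arc in the chain joins these two.

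The plateau does not touch $Q_4$, so both of its ends are at bounded distance from $o$ in $M_0$. Consecutive copies of $[c_{23}]$ in it are glued along $Q_3$. Consequently a point of the low arc at distance $n$ from the nearer end is joined to $o$ by a path in $M_0$ of length $O(1+\sqrt n)$.

On the chain choose a smooth function $\xi$ which increases by $1$ under the shift and is constant on each cusp. Arrange that the surfaces $\Pi_n=\{\xi=n\}$, $n\ge0$, are compact and avoid the cusps, and that $\Pi_0$ lies just above $T$. Set $\xi=0$ below $\Pi_0$.

Let $\G=(-\Delta)^{-1}$, and let $\beta_p$ be a bump of integral $1$ and fixed size near $p\in M_0$. If $p$ is joined to $o$ by a path of length $n$ in $M_0$, then
\begin{equation}\label{res}
\G\beta_p\lesssim n+1 .
\end{equation}
Indeed $(\int\beta_pf)^2\lesssim(n+1)\int|\nabla f|^2$ for compactly supported $f$, by the Poincar\'e inequality along the path and in a funnel. Local estimates and the maximum principle then give (\ref{res}). The same bound holds for the Dirichlet Green operator of a domain, if the path leads from $p$ to a ball of fixed size in the complement. The mean exit time from $p$ is then $\lesssim(n+1)(1+\text{volume})$.

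\begin{lemma}\label{return}
If $p\in M_0$ is joined to $o$ by a path of length $n$ in $M_0$, then
$$\int_0^\infty(1+t)^{0.16}\langle\beta_o,e^{t\Delta}\beta_p\rangle\,dt\lesssim\sqrt{n+1}.$$
\end{lemma}

\begin{proof}
By Cauchy--Schwarz and (\ref{res}), it suffices to bound $\int(1+t)^{0.32}\langle\beta_o,e^{t\Delta}\beta_o\rangle dt$.

For $m\ge2$ let $\zeta=1$ on $Y$ and the funnels. Let $\zeta=(1-i/m)^+$ on the runs of length $i$, on the piece following each of them, and on the $i$th period above the plateau. Smooth $\zeta$ across the gluing surfaces in $M_0$, and extend it by $P$. In $M_0$ its gradient is $O(1/m)$ and is supported on $O(m)$ pieces. So
$$\int_{\partial M_0}|\zeta(x+z)-\zeta(x)|^2d\sigma\lesssim\min(|z|^2/m,|z|).$$
By (\ref{Douglas}) and Lemma~\ref{tails}, $\int|\nabla\zeta|^2\lesssim(\log m)/m$. Outside the funnels, $\int\zeta^2\lesssim m^2$.

The function $g=\G\beta_o$ is bounded. At distance $\varrho$ into a funnel it is $O(e^{-2\varrho})$, so it is square integrable on the funnels. Use $g\zeta$ in the variational formula for $\langle\beta_o,(\lambda-\Delta)^{-1}\beta_o\rangle$. This gives
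$$\langle\beta_o,(\G-(\lambda-\Delta)^{-1})\beta_o\rangle\le\int g^2|\nabla\zeta|^2+\lambda\int g^2\zeta^2\lesssim\frac{\log m}m+\lambda m^2.$$
With $\lambda=1/t$ and $m\approx t^{1/3}$ we get $\int_t^\infty\langle\beta_o,e^{s\Delta}\beta_o\rangle ds\lesssim t^{-1/3}\log t$ for large $t$. This is enough, since $0.32<\frac13$.
\end{proof}

The slope is part of a bi-infinite periodic manifold. On that manifold there is a harmonic function $\ell$ which increases by $1$ under the shift. In each of the two rank one cusps coming from $c_{14}$ it is a nonconstant linear function plus a bounded one, and in each other cusp it is bounded. To construct it, take a smooth function with the same equivariance which is linear or constant in each cusp. Then subtract a bounded solution of Poisson's equation on the finite volume quotient.

Regard $\ell$ as a function on the slope, normalized to have maximum $0$ on the part of the first period in $M_0$. Choose a bounded cross-section of the slope minus $T$, avoiding the other cusps, a large but fixed number of periods up. Let $D$ be the closed part of $X_L\setminus\operatorname{int}T$ below it. From now on the low arc means $\partial T\cap D$. On the part of $M_0\setminus D$ below $\Pi_0$, let $\ell^*=\ell$ on the slope and $\ell^*=L$ above it.

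\begin{lemma}\label{escape}
Let $v(p)$ be the probability that Brownian motion from $p$ hits $\Pi_{L^3}$ before $D$. For $p\in M_0\setminus D$ below $\Pi_0$,
$$v(p)\lesssim\frac{\ell^*(p)}{L^3\sqrt{\log L}}.$$
\end{lemma}

\begin{proof}
We first show that $\mu=\max_{\Pi_0}v$ satisfies
\begin{equation}\label{top}
\mu\lesssim\frac1{L^2\log L}.
\end{equation}
Comparison with $\xi/L^3$ shows that $v$ has energy $\lesssim L^{-3}$. So $\min(v,\mu)$ has energy $\lesssim\mu L^{-3}$.

By Harnack's inequality, $w=\min(v,\mu)/\mu$ is bounded below on an annulus of unit width at the top of $\partial T$. It vanishes on such an annulus in the low arc, at distance $O(L)$. We claim that its energy in $T$ is $\gtrsim(\log L)/L$. If the energy is less than $(\log L)/L$, then by Cauchy--Schwarz the averages of $w$ over the two annuli change by only $O(e^d\sqrt{(\log L)/L})$ when the annuli are pushed to depth $d$. So for each $d\le\frac14\log L$ the tangential energy at depth $d$ is $\gtrsim1/L$. The claim follows, and with it (\ref{top}).

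Next we construct a superharmonic function. Its form is suggested by the fluctuation theory of random walks with infinite variance. Let $f$ be smooth and increasing, zero on $(-\infty,1]$, with
$$f(s)=s\,b(\log s),\qquad b(k)=k^{-1/2}+k^{-1},$$
for large $s$. As $f$ is eventually concave, $f(\ell)$ is superharmonic where $\ell$ is large.

In the periodic manifold, let $p$ lie on the boundary of a rank one cusp. Put $s=\ell(p)$, $k=\log s$ and $\delta=\ell(p+z)-s$. Since $\ell$ is harmonic,
$$\N f(\ell)(p)=\int\big[f(s+\delta)-f(s)-f'(s)\delta\big]J(dz)=\int f''(s+t)\,m(t)\,dt.$$
Here $m(t)=\int(\delta-t)^+dJ$ for $t>0$, and $m(t)=\int(t-\delta)^+dJ$ for $t<0$. The function $m$ is integrable near $0$. We have $\delta=\kappa z_1+O(1)$ with $\kappa\ne0$, so Lemma~\ref{sharpJ} gives
$$m(t)=\frac{\kappa^2}{2|t|}+O(|t|^{-3/2})\qquad(|t|\ge1).$$

The range $t>s/2$ contributes a negative amount. Up to errors $O(k^{-3/2}/s)$, the range $|t|\le s/2$ contributes $\kappa^2kb'(k)/s$, and the range $t<-s/2$ contributes $\kappa^2f'(s/2)/(2s)$, or equivalently $\kappa^2b(k)/(2s)$. Since $kb'+\frac12b=-\frac1{2k}$, for large $s$ we obtain
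\begin{equation}\label{super}
\N f(\ell)(p)\le-\frac{\kappa^2}{4s\log s}.
\end{equation}

On $X_L\setminus T$ let $\phi=\min(f(\ell),f(L/2))$ on the slope, $\phi=0$ below it and $\phi=f(L/2)$ above it. Extend $\phi$ harmonically to $T$. Consider a point of $\partial T\setminus D$ where $\phi<f(L/2)$. Seen from there, the boundary values of $\phi$ are at most those of $f(\ell)$ in the periodic model, except beyond the far end of the low arc. That part adds only $O(L\cdot L^{-4})$ to (\ref{super}). So $\phi$ is superharmonic off $D$, provided the cross-section was chosen high enough.

The probability of hitting $\Pi_0$ before $D$ is therefore at most $\phi(p)/f(L/2)\lesssim\ell^*(p)\sqrt{\log L}/L$. Multiplying by (\ref{top}) proves the lemma.
\end{proof}

\section{Tall stacks have small content}\label{content}

Identify the universal cover of $X_L$ with $\B$, so that $0$ lies over $o$, and write $\|p\|=\rho(0,p)$. Each lift of a funnel is a half-space over an open disk, which we call a \emph{funnel disk}. Let $E_L\subset S^2$ be the complement of the union of the funnel disks.

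\begin{prop}\label{small}
If $\varphi_1=o(\varphi)$, then $H_{\varphi_1}^\infty(E_L)\to0$ as $L\to\infty$.
\end{prop}

Put $\psi_1(t)=\sup_{0\le s\le t}e^{2s}\varphi_1(e^{-s})$ and $\eps=\sup_{t\ge L}\psi_1(t)/\psi(t)$. Then $\eps\to0$ as $L\to\infty$. By Frostman's lemma \cite{Car} there is a measure on $E_L$, of mass $\gtrsim H^\infty_{\varphi_1}(E_L)$, giving mass at most $\varphi_1(r)$ to each disk of radius $r$. Let $H$ be its Poisson integral. We must show that $H(0)$ is small. Summing over annuli gives
\begin{equation}\label{frost}
H(p)\lesssim\psi_1(\|p\|)\le\eps\,\psi(L+\|p\|).
\end{equation}
At distance $\varrho$ into a funnel this holds with an extra factor $e^{-2\varrho}$, since the measure vanishes on the funnel disk.

Let $B_t$ be Brownian motion in $\B$, and let $\tau_n$ be the time its projection hits $\Pi_n$. The region below $\Pi_n$ consists of a compact part, finitely many cusps and the funnels, so its Dirichlet Laplacian has a spectral gap. Hence $\Ex[e^{-4\varrho(B_t)};t<\tau_n]$ decays exponentially, where $\varrho=0$ outside the funnels. By (\ref{frost}) and Cauchy--Schwarz, $\Ex[H(B_t);t<\tau_n]\to0$. Thus, for $p$ below $\Pi_n$ and any stopping time $\tau\le\tau_n$,
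\begin{equation}\label{stop}
H(p)=\Ex_p[H(B_\tau);\tau<\infty].
\end{equation}

The next lemma is a quantitative version of the lower half of the law of the iterated logarithm, for the chain.

\begin{lemma}\label{lil}
If $p$ lies over $\Pi_{L^3}$, then $H(p)\lesssim\eps L^3\sqrt{\log(L+\|p\|)}$.
\end{lemma}

\begin{proof}
The bi-infinite chain carries a harmonic function which differs from $\xi$ by a bounded amount. Cut it off near $\Pi_0$ and correct it by a Green potential. By (\ref{res}) we get a harmonic function $h=\xi+O(L)$ on $X_L$ which is $O(Le^{-2\varrho})$ in the funnels. It is positive by the maximum principle.

We use the Doob transform of $B_t$ by $h$, with expectation $\Ex^h$. Its drift is bounded, so the mean distance it travels is $\lesssim1+{}$the mean time. We need two estimates.

(a) Starting on $\Pi_m$ with $L^3\le m\le n$, we have $\Ex^h\tau_n\lesssim n^2$. Indeed, the mean time is the Green potential of $h$ in the region below $\Pi_n$, divided by $h\approx m$. By (\ref{res}) the Green function is $O(m)$ away from its pole, and it decays in the funnels. The integral of $h$ over the rest of the region is $O(n^2)$.

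(b) Starting on $\Pi_{js}$ with $j\ge1$ and $s\ge L^3$, the process has probability at least $\frac14$ of reaching $\Pi_{(j+1)s}$ at distance $O(s^2)$ from its starting point. Indeed, ordinary Brownian motion leaves the region between $\Pi_{(j-1)s}$ and $\Pi_{(j+1)s}$ in mean time $O(s^2)$. It leaves through the top with probability $\frac12+O(L/s)$, and the transform only increases the weight of those paths.

Let $R_0=\lceil L^3+\|p\|\rceil$, $\lambda=\log R_0$, $N=\lfloor\frac14\log\lambda\rfloor$ and $n=\lceil\lambda^{3/4}\rceil$. Let $R_i=R_0q^i$, where $q$ is a multiple of $N$ between $\lambda$ and $2\lambda$. Note that $\log R_n\lesssim\lambda$. Let $d_i$ be the value of $\|B_t\|$ at time $\tau_{R_i}$. By (a), $\Ex^hd_i\lesssim R_i^2$.

Take $s=R_{i+1}/N$. Use (a) to go from $\Pi_{R_i}$ to $\Pi_s$, and then use (b) $N-1$ times. This shows that, given the past,
$$d_{i+1}\le d_i+CR_{i+1}^2/N$$
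with probability at least $4^{-N}\ge\lambda^{-1/2}$. By Markov's inequality, the probability that $d_i>R_{i+1}^2/N$ for some $i<n$ is $\lesssim nN/\lambda^2$.

Stop at $\tau_{R_i}$ for the first $i\ge1$ with $d_i\le(C+1)R_i^2/N$. Stop at $\tau_{R_n}$ if there is no such $i\le n$. This last event has probability
$$\lesssim nN\lambda^{-2}+(1-\lambda^{-1/2})^n\lesssim1/\lambda .$$
Off this event, (\ref{frost}) gives
$$H/h\lesssim\eps\,\psi(R_i^2/N)/R_i\lesssim\eps\sqrt\lambda$$
at the stopping point. On this event, $H/h\lesssim\eps\sqrt{\lambda\log\lambda}\,(1+d_n/R_n^2)^{2/3}$. By H\"older's inequality it contributes $\lesssim\eps\sqrt{\lambda\log\lambda}\,\lambda^{-1/3}$ to the mean. Now (\ref{stop}) gives $H(p)\lesssim h(p)\,\eps\sqrt\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{small}]
Write $\tau=\tau_{L^3}$, let $\tau_D$ be the hitting time of $D$, and put
$$H^+(p)=\Ex_p[H(B_\tau);\tau<\tau_D]\le H(p).$$
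By Lemma~\ref{lil},
$$H(B_\tau)\lesssim\eps L^3\sqrt{\log L}\,\big(1+L^{-10}\|B_\tau\|^{0.01}\big).$$
If $p$ lies over $M_0\setminus D$ and below $\Pi_0$, then $\Ex_p\min(\tau,\tau_D)\lesssim L^6$. So Lemma~\ref{escape} gives
$$H^+(p)\lesssim\eps\,\ell^*(p)(1+\|p\|)^{0.01}.$$
The two factors $\sqrt{\log L}$ have cancelled. We also have $H^+(p)\lesssim(1+\|p\|)^{0.51}$ by (\ref{frost}). Taking a geometric mean,
\begin{equation}\label{mean}
H^+(p)\lesssim(\eps\,\ell^*(p))^{0.7}(1+\|p\|)^{0.16}.
\end{equation}

Below the lift of $\Pi_{L^3}$, the function $H^+$ is subharmonic and vanishes over $D$. Its Riesz measure $\nu$ lies over $\partial D$, which consists of the low arc and the bounded cross-section. By (\ref{stop}), its least harmonic majorant is $H$. Hence $H(0)\le\int G_\B(0,\cdot)\,d\nu$, where $G_\B$ is the Green function of $\B$.

Cover $\partial D$ by balls of a small fixed radius. Give a ball the index $n\ge1$ if its center $w$ is at distance about $n$ from the nearer end of the low arc. Balls on the cross-section get index $1$. Each index occurs a bounded number of times.

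Let $\tilde w$ be a lift of $w$. The $\nu$-measure of the ball about $\tilde w$ is at most a constant times the maximum of $H^+$ on the doubled ball. In a lift of $T$ we have $H^+=PH^+$. On its boundary, $H^+(\tilde w+z)$ vanishes unless $1+|z|\gtrsim n$. Moreover $\ell^*(\tilde w+z)\lesssim1+|z|$ and $\|\tilde w+z\|\le\|\tilde w\|+C\log(2+|z|)$. So by (\ref{mean}) and Lemma~\ref{tails}, the ball has measure
$$\lesssim\eps^{0.7}(1+\|\tilde w\|)^{0.16}\,n^{-1.3}\log(2n).$$

The heat kernel of $\B$ at distance $r$ is $(4\pi t)^{-3/2}\frac r{\sinh r}e^{-t-r^2/4t}$. A fixed fraction of its integral in $t$ comes from $t\ge r/2$. Therefore, by Lemma~\ref{return},
$$\sum_{\tilde w}G_\B(0,\tilde w)(1+\|\tilde w\|)^{0.16}\lesssim\int_0^\infty(1+t)^{0.16}\langle\beta_o,e^{t\Delta}\beta_w\rangle dt\lesssim n^{1/4},$$
since $w$ is joined to $o$ by a path of length $O(\sqrt n)$. Altogether
$$H^\infty_{\varphi_1}(E_L)\lesssim H(0)\lesssim\eps^{0.7}\sum_nn^{-1.05}\log(2n)\lesssim\eps^{0.7}.\qedhere$$
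\end{proof}

\section{Proof of Theorem~\ref{B}}\label{pfB}

Mark each slab by its bottom, so that its holonomy is a representation of $\pi_1(S)$. Let $\mathcal R$ be the closure of the set of these representations. Its elements are discrete and faithful \cite{Jo}, and they send the bottom pants curves to parabolics.

A funnel disk of a slab is determined by an ordered triple of parabolic fixed points of a conjugate of a bottom pants group. So it is defined for each $\theta\in\mathcal R$, and it varies continuously with $\theta$. These disks miss the limit set $\Lambda(\theta)$. Indeed, for slabs they contain no loxodromic fixed points, and this property passes to limits.

We construct slabs $Y_i$ with holonomy $\theta_i$, and closed neighborhoods $\mathcal U_i$ of $\theta_i$ in $\mathcal R$. The $\mathcal U_i$ will be nested, with diameters tending to $0$. For $i\ge1$ and all $\theta\in\mathcal U_i$ we will have
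\begin{equation}\label{goal}
H^\infty_{\varphi_1}(\Lambda(\theta))\le1/i,\qquad\delta(\theta)\ge2-2/i.
\end{equation}
Start with any slab $Y_0$ and any $\mathcal U_0$.

Given $Y_{i-1}$, form $X_L$ with $Y=Y_{i-1}$. By Proposition~\ref{small}, for large $L$ the compact set $E_L$ is covered by finitely many open disks with $\sum\varphi_1(r_j)<1/i$. These disks, together with finitely many funnel disks of $X_L$, cover $S^2$.

Only finitely many elements of $\pi_1(X_L)$ are needed to produce those funnel disks. So we may cut off the chain after finitely many periods without losing them. Fill the resulting finite stack with large $n$, and call the filled slab $Y_i$. Its holonomy $\theta_i$ is as close as we like to $\theta_{i-1}$, so we may assume it is interior to $\mathcal U_{i-1}$. It has funnel disks as close as we like to the chosen ones. Covering $S^2$ by finitely many open disks is an open condition. So the first inequality in (\ref{goal}) holds for all $\theta$ near $\theta_i$.

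The volume of $Y_i$ is as large as we wish if $L$ is large, while the topology of its boundary is fixed. Canary \cite{Can} showed that the bottom of the spectrum $\lambda_0$ of a geometrically finite hyperbolic $3$-manifold $M$ of infinite volume satisfies
$$\lambda_0\lesssim|\chi(\partial C(M))|/\operatorname{vol}C(M).$$
We have $\delta(\theta_i)\ge1$, since the group contains a Fuchsian lattice. So Sullivan's formula $\lambda_0=\delta(2-\delta)$ \cite{Su3} applies, and we may assume $\delta(\theta_i)>2-1/i$. The critical exponent is lower semicontinuous under algebraic convergence \cite{BJ1}. Hence (\ref{goal}) holds on a small enough $\mathcal U_i$.

Let $G$ be the image of the representation lying in all the $\mathcal U_i$. It is isomorphic to $\pi_1(S)$, and its funnel disks lie in $\Omega(G)$, so it is Kleinian. It has $\delta(G)=2$, so it is geometrically infinite \cite{Su2,Tu}. Finally $H^\infty_{\varphi_1}(\Lambda(G))=0$, and hence $H_{\varphi_1}(\Lambda(G))=0$. \qed

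\begin{thebibliography}{99}
\bibitem{Ag} I. Agol, \emph{Small 3-manifolds of large genus}, Geom. Dedicata 102 (2003); arXiv:math/0205091.
\bibitem{BJ1} C. J. Bishop and P. W. Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. 179 (1997), 1--39; arXiv:math/9403222.
\bibitem{BJ2} C. J. Bishop and P. W. Jones, \emph{The law of the iterated logarithm for Kleinian groups}, in Lipa's Legacy, Contemp. Math. 211, 1997.
\bibitem{BO} F. Bonahon and J.-P. Otal, \emph{Vari\'et\'es hyperboliques \`a g\'eod\'esiques arbitrairement courtes}, Bull. London Math. Soc. 20 (1988).
\bibitem{Bou} A. Boulanger, \emph{A stochastic approach to counting problems}, arXiv:1811.02899.
\bibitem{Bow} B. H. Bowditch, \emph{Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. 113 (1993).
\bibitem{Can} R. D. Canary, \emph{On the Laplacian and the geometry of hyperbolic 3-manifolds}, J. Differential Geom. 36 (1992).
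\bibitem{Car} L. Carleson, \emph{Selected Problems on Exceptional Sets}, Van Nostrand, 1967.
\bibitem{CFY} Z.-Q. Chen, M. Fukushima and J. Ying, \emph{Traces of symmetric Markov processes and their characterizations}, Ann. Probab. 34 (2006).
\bibitem{Da} E. B. Davies, \emph{Heat Kernels and Spectral Theory}, Cambridge Univ. Press, 1989.
\bibitem{EM} D. B. A. Epstein and A. Marden, \emph{Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces}, London Math. Soc. Lecture Note Ser. 111, 1987.
\bibitem{FN} D. H. Fuk and S. V. Nagaev, \emph{Probability inequalities for sums of independent random variables}, Theory Probab. Appl. 16 (1971).
\bibitem{HL} G. H. Hardy and J. E. Littlewood, \emph{A maximal theorem with function-theoretic applications}, Acta Math. 54 (1930).
\bibitem{Jo} T. J{\o}rgensen, \emph{On discrete groups of M\"obius transformations}, Amer. J. Math. 98 (1976).
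\bibitem{KL} M. Kapovich and B. Liu, \emph{Hausdorff dimension of non-conical limit sets}, Trans. Amer. Math. Soc. 373 (2020).
\bibitem{MY} M. Mj and W. Yang, \emph{Hausdorff dimension of non-conical and Myrberg limit sets}, arXiv:2506.04955.
\bibitem{Su1} D. Sullivan, \emph{Growth of positive harmonic functions and Kleinian group limit sets of zero planar measure and Hausdorff dimension two}, Lecture Notes in Math. 894, 127--144.
\bibitem{Su2} D. Sullivan, \emph{Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups}, Acta Math. 153 (1984), 259--277.
\bibitem{Su3} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987).
\bibitem{Th} W. P. Thurston, \emph{The Geometry and Topology of Three-Manifolds}, Princeton lecture notes, 1978--80.
\bibitem{Tu} P. Tukia, \emph{The Hausdorff dimension of the limit set of a geometrically finite Kleinian group}, Acta Math. 152 (1984).
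\end{thebibliography}
\end{document}
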